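\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathsf I}
\newcommand{\C}{\mathsf C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\bff}{\mathbf f}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

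\title{Principal components of spiked covariance matrices\\ across the BBP transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic joint distribution of the largest eigenvalues of a real spiked sample covariance matrix and of the projections of their eigenvectors onto deterministic directions, when the dimension is comparable to the sample size. The spikes may be subcritical, critical, supercritical or divergent, and they may be arbitrarily close to one another. The standardized entries need only satisfy $s^4\PP(|x|>s)\to0$, and this condition is necessary. The outliers and their eigenvectors are described by a matrix-valued Gaussian analytic function. The next eigenpairs are described by a matrix-valued Airy--Green function. Their limit is independent of the outliers, and it depends neither on the law of the entries nor on the directions of the spikes. This extends a theorem of Bao, Ding, Wang and Wang to all spikes and to the optimal tail condition, and it proves universality of eigenvalues and eigenvectors in the critical window.
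\end{abstract}

\section{Introduction}

Principal component analysis rests on the largest eigenvalues of a sample covariance matrix and on their eigenvectors. Tests and confidence sets for these quantities require their joint distribution. In high dimension, this distribution depends on whether the population eigenvalues lie above, near or below a detection threshold, and on how close they are to each other. In an application, neither is known in advance. We determine the limiting distribution in all of these situations for the spiked model of Johnstone \cite{J}.

Let $X=(x_{i\nu})$ be a real $M\times N$ random matrix, and let
\[
Q=\Sigma^{1/2}XX^*\Sigma^{1/2},\qquad \Sigma=I_M+\sum_{a=1}^p d_av_av_a^* .
\]
We write $\mu_1\ge\mu_2\ge\cdots$ for the eigenvalues of $Q$ and $\xi_1,\xi_2,\dots$ for orthonormal eigenvectors.

\begin{asm}\label{asm}
(i) (Dimensions.) $y=M/N\in(\tau_1,\tau_2)$ for constants $0<\tau_1<\tau_2$.

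(ii) (Spikes.) The integer $p$ is fixed. The numbers $d_1\ge\dots\ge d_p\ge0$ and the orthonormal vectors $v_1,\dots,v_p$ are deterministic, and may depend on $N$ in any way.

(iii) (Entries.) The $x_{i\nu}$ are independent, with $\E x_{i\nu}=0$, $\E x_{i\nu}^2=1/N$ and
\begin{equation}\label{tail}
\lim_{s\to\infty}\ \sup_{N,i,\nu}\ s^4\,\PP\big(|\sqrt N x_{i\nu}|>s\big)=0 .
\end{equation}
\end{asm}

We allow $d_a=0$. Hence any fixed number of deterministic directions $w$ can be placed in the span of $V=(v_1,\dots,v_p)$, and the generalized components $\langle w,\xi_j\rangle$ are determined by the vectors $V^*\xi_j$.

\subsection{Previous related results}

Baik, Ben Arous and P\'ech\'e \cite{BBP} discovered that a spike produces an outlier when it exceeds $\sqrt y$, and that the transition occurs in a window of width $N^{-1/3}$.

Above this window, the fluctuations for fixed spikes were studied by Paul \cite{Paul} and by Bai and Yao \cite{BY}. Jiang and Bai \cite{JB} and Pu, Zhang, Hu and Bai \cite{PZHB} allow a general bulk of population eigenvalues and weak moment assumptions, for well separated spikes. The result closest to ours is due to Bao, Ding, Wang and Wang \cite[Theorems 2.5 and 2.9]{BDWW}. They obtain the law of the generalized components of the outlier eigenvectors under four restrictions.
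\begin{enumerate}
\item The entries have moments of all orders, and common third and fourth cumulants.
\item The spike exceeds $\sqrt y+N^{-1/3+\varepsilon}$.
\item Every other spike either equals it or is separated from it by $N^\varepsilon$ times the scale of fluctuation.
\item The ratio $y$ stays away from $1$ if the spike diverges.
\end{enumerate}
Overlapping outlier eigenvalues of deformed Wigner matrices were treated by Knowles and Yin \cite{KY14}.

The law of the non-outlier eigenvectors was found by Bloemendal, Knowles, Yau and Yin \cite{BKYY}, for entries with all moments and spikes at distance at least $N^{-1/3+\varepsilon}$ from $\sqrt y$.

Inside the window, Bloemendal and Vir\'ag \cite{BV1,BV2} found the eigenvalue law for real Gaussian entries. F\'eral and P\'ech\'e \cite{FP} proved universality of the largest eigenvalue for diagonal $\Sigma$ and a class of sub-Gaussian entries. Bykhovskaya, Gorin and Sodin \cite{BGS} expressed the critical eigenvalue as a root of a random meromorphic function, which they named the Airy--Green function. Critical eigenvectors were studied by Bao and Wang \cite{BW} for the GUE, and by Bao, Wang and Zhu \cite{BWZ} for the GOE, the GUE and rank-one Gaussian $\beta$-ensembles. The latter paper expresses the overlap through the derivative of the Airy--Green function. We know of no earlier result on critical eigenvectors for non-Gaussian entries.

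Condition \eqref{tail} is due to Lee and Yin \cite{LY}. Ding and Yang \cite{DY} showed that it characterizes the Tracy--Widom limit for covariance matrices without spikes.

\subsection{Overview of the results}

Theorem \ref{thm:out} describes the outliers. It removes the four restrictions listed above, and it also gives the law of individual eigenvectors when outliers overlap. Theorem \ref{thm:edge} describes any fixed number of further eigenpairs, whether or not some spikes are critical. Together they cover every sequence of spikes under Assumption \ref{asm}. Section \ref{sec:test} derives a test whose calibration requires no knowledge of the regime.

The model is that of \cite{BDWW}. We do not treat a general bulk, a growing number of spikes, or $y\to0,\infty$. Our error terms are negligible in probability, whereas the stronger hypotheses of \cite{BDWW} give polynomially small errors.

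\medskip\noindent\textbf{Notation.} The symbol $^*$ denotes the transpose, without conjugation. We write $o_P$ and $O_P$ for orders in probability. For random vectors, $\mathsf X_N\simeq\mathsf Y_N$ means that both sequences are tight and $\E h(\mathsf X_N)-\E h(\mathsf Y_N)\to0$ for every bounded continuous $h$. An event is \emph{overwhelming} if it fails with probability $O(N^{-K})$ for every $K$. We write $A\prec B$ if $|A|\le N^\varepsilon B$ is overwhelming for every $\varepsilon>0$. The number of positive eigenvalues of a symmetric matrix is $n_+(\cdot)$. Divided differences are $F[z,z']=(F(z)-F(z'))/(z-z')$, with $F[z,z]=F'(z)$.

\medskip\noindent\textbf{Organization.} Sections \ref{sec:main} and \ref{sec:test} state the results. Section \ref{sec:pre} collects preliminaries. Section \ref{sec:green} represents the eigenpairs through the Green function and states the key Proposition \ref{prop}, from which Section \ref{sec:proof} deduces the theorems. The proposition is proved in Appendices \ref{app:A} and \ref{app:B}.

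\section{Main results, proof strategy and novelties}\label{sec:main}

\subsection{Main results}

Put $D=\diag(d_1,\dots,d_p)$, $\lambda_+=(1+\sqrt y)^2$, $\sigma=(1+\sqrt y)^{4/3}y^{-1/6}$, and
\[
\theta(d)=1+d+y+\frac yd,\qquad \vartheta(d)=\frac{d^2-y}{d(d+y)},\qquad
\omega_a=\sigma N^{1/3}\Big(\frac1{1+\sqrt y}-\frac1{1+d_a}\Big).
\]
The law of the entries enters through truncated fourth moments:
\[
\beta_{i\nu}=\E\min\{N^2x_{i\nu}^4,N^{3/2}x_{i\nu}^2\},\qquad
\kappa_i=\frac1N\sum_\nu\beta_{i\nu}-3,\qquad
\bar\beta=\sum_i(\kappa_i+3)\|V^*e_i\|^4 .
\]
For $N\ge4$ we have $1\le\beta_{i\nu}\le C\log N$. The lower bound follows from $\min\{u^2,\sqrt Nu\}\ge2u-1$ for $u\ge0$, and the upper bound from \eqref{tail}. For a common law with finite fourth moment, $\kappa_i$ tends to the fourth cumulant and $\bar\beta=O(1)$. For $d>\sqrt y$ set
\[
\fn(d)=\Big(\frac{d^2}{d^2-y}+\bar\beta\Big)^{1/2},\qquad \ell(d)=\frac{(1+d)\,\fn(d)}{\sqrt N}.
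\]

We pass to a subsequence along which each $\omega_a$, and each ratio $(d_b-d_a)/\ell(d_a)$ with $\omega_a\to+\infty$, has a limit in $[-\infty,\infty]$. Every sequence has such a subsequence, so this is not a hypothesis. Let $r_0$ be the number of $a$ with $\omega_a\to+\infty$, that is, with $N^{1/3}(d_a-\sqrt y)\to+\infty$. Let $\C$ be the set of \emph{critical} indices, for which $\omega_a$ has a finite limit.

For $a\le r_0$ we have $\ell(d_a)=o(d_a-\sqrt y)$. Therefore the relation $d_b-d_a=O(\ell(d_a))$ divides $\{1,\dots,r_0\}$ into intervals, which we call \emph{clusters}.

Let $W_0,W_1,\dots$ be independent centred Gaussian symmetric $p\times p$ matrices with
\[
\E (W_n)_{ab}(W_n)_{ce}=\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc}+\one_{n=0}\sum_i\kappa_iv_a(i)v_b(i)v_c(i)v_e(i).
\]
This is a covariance because $\kappa_i\ge-2$. Define
\[
\cZ(d)=\sum_{n\ge0}W_n\Big(\frac{\sqrt y}d\Big)^n,\qquad |d|>\sqrt y .
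\]

For a cluster $\I$, fix one of its spikes $d$, and put $\ell=\ell(d)$, $\I^c=\{1,\dots,p\}\setminus\I$ and
\[
\rho_b=\sqrt{\frac{1+d_b}{1+d}}\;\frac{\ell}{d-d_b},\qquad b\in\I^c .
\]
Let $\hat d_j>\sqrt y$ solve $\theta(\hat d_j)=\mu_j$, and let $\hat D=\diag(\hat d_j)_{j\in\I}$. Split the matrix $(\langle v_a,\xi_j\rangle)_{a\le p,\,j\in\I}$ into its blocks $\Xi_\I$ and $\Xi_{\I^c}$ of rows, and write
\[
\Xi_\I=\Pi^{1/2}U,\qquad \Xi_{\I^c}=L\,\Xi_\I ,
\]
where $\Pi$ is positive definite and $U$ is orthogonal. The matrices $\hat D,U,\Pi,L$ determine all eigenvalues and generalized components of the cluster.

\begin{thm}\label{thm:out}
Suppose that Assumption \ref{asm} holds. For each cluster $\I$, the matrices above are defined with probability tending to one. There are random symmetric $p\times p$ matrices $A,B$ such that
\begin{align}
U\hat DU^*&=D_\I+\ell\,\big(A_{\I\I}+o_P(1)\big),\label{o1}\\
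L_{ba}&=\rho_b\big(A_{ba}+o_P(1)\big),\qquad b\in\I^c,\ a\in\I,\label{o2}\\
\Pi&=\vartheta(D_\I)+\frac{\ell}{d^2}B_{\I\I}-\vartheta(d)L^*L+o_P\Big(\frac\ell{d^2}+\vartheta(d)\|\rho\|^2\Big).\label{o3}
\end{align}
Jointly over all clusters, with the same function $\cZ$,
\begin{equation}\label{o4}
(A,B)\simeq\frac1{\fn(d)}\big(\cZ(d),\ d^2(\vartheta\cZ)'(d)\big).
\end{equation}
\end{thm}

Let ${\rm P}_\I=\sum_{j\in\I}\xi_j\xi_j^*$ and $w=\sum_aw_av_a$. Let $w_\I=(w_a\one_{a\in\I})_a$ and $\varsigma=(\rho_bw_b\one_{b\in\I^c})_b$. Then $\langle w,{\rm P}_\I w\rangle$ is the quadratic form of $\Pi$ at $w_\I+L^*w_{\I^c}$. Since $\Pi=\vartheta(d)(I+o_P(1))$, as the proof shows, we obtain the following expansion.

\begin{cor}\label{cor}
Under Assumption \ref{asm},
\begin{align*}
\langle w,{\rm P}_\I w\rangle={}&\sum_{a\in\I}\vartheta(d_a)w_a^2+\frac\ell{d^2}w_\I^*Bw_\I
+\vartheta(d)\Big[2w_\I^*A\varsigma+\sum_{a\in\I}(A\varsigma)_a^2-\sum_{b\in\I^c}\rho_b^2(Aw_\I)_b^2\Big]\\
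&+o_P\Big(\frac\ell{d^2}\|w_\I\|^2+\vartheta(d)\big[\|w_\I\|\|\varsigma\|+\|\varsigma\|^2+\|\rho\|^2\|w_\I\|^2\big]\Big).
\end{align*}
\end{cor}

For a cluster of equal spikes, these are the five terms of \cite[Theorem 2.5]{BDWW}, up to the stated error. If $\bar\beta\to\infty$, which requires unbounded fourth moments, the scale $\ell$ can exceed the scale in \cite{BDWW}. Some entries of the limit in \eqref{o4} may then vanish.

We turn to the remaining eigenpairs. Let $\fa_1>\fa_2>\cdots$ be the Airy$_1$ point process. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\mathbb R^p$, independent of $(\fa_k)$. Define
\begin{equation}\label{airy}
\ft(\zeta)=\lim_{T\to\infty}\Big[\sum_k\Big(\frac1{\zeta-\fa_k}-\frac1{\ii T-\fa_k}\Big)-\sqrt{\ii T}\Big],\qquad
\cA(\zeta)=\ft(\zeta)I_p+\sum_k\frac{g_kg_k^*-I_p}{\zeta-\fa_k},
\end{equation}
where $T$ runs through the integers. Appendix \ref{app:B} shows that these are almost surely well defined meromorphic functions, real on the real axis. For $p=1$, $\cA$ is the Airy--Green function of \cite{BGS}, which is normalized there by a cutoff; we do not use this identification.

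If $\C\ne\emptyset$, let $\Omega=\diag(\lim\omega_a)_{a\in\C}$. Let $\fb_1>\fb_2>\cdots$ be the real zeros of $\det(\cA_{\C\C}+\Omega)$, and let $u_j\in\mathbb R^\C$ satisfy
\begin{equation}\label{uj}
(\cA_{\C\C}(\fb_j)+\Omega)u_j=0,\qquad -u_j^*\cA_{\C\C}'(\fb_j)u_j=1 .
\end{equation}
By Lemma \ref{lem:roots}, this determines $u_j$ up to sign. If $\C=\emptyset$, let $\fb_j=\fa_j$. We multiply the $u_j$ and the $\xi_j$ by independent uniform signs.

\begin{thm}\label{thm:edge}
Suppose that Assumption \ref{asm} holds, and fix $n$. Jointly in distribution for $j\le n$, $a\in\C$ and $b\notin\C$,
\begin{align*}
\sigma^{-1}N^{2/3}(\mu_{r_0+j}-\lambda_+)&\longrightarrow\fb_j,\\
\big((1+\sqrt y)M\big)^{1/6}\langle v_a,\xi_{r_0+j}\rangle&\longrightarrow u_j(a),\\
\sqrt N\,\frac{d_b-\sqrt y}{\sqrt{1+d_b}}\,\langle v_b,\xi_{r_0+j}\rangle&\longrightarrow\gamma_{jb}.
\end{align*}
Here the $\gamma_{jb}$ are independent standard Gaussian variables, independent of $(\fb_j,u_j)_{j\le n}$. The variables on the left are asymptotically independent of the matrices $(A,B)$ of all clusters.
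\end{thm}

\begin{rmk}
Condition \eqref{tail} is necessary, by the argument of \cite{LY,DY}. Suppose that the $\sqrt Nx_{i\nu}$ have a fixed common law violating it. For every $K$, along a subsequence of $N$, some $x_{i\nu}^2$ exceeds $K$ with probability bounded away from zero. Since $\mu_1\ge\max x_{i\nu}^2$, the conclusion for $\mu_1$ then fails for every bounded family of spikes.
\end{rmk}

\subsection{Proof strategy and novelties}

As in \cite{Paul,BY}, a Schur complement reduces the eigenvalue problem to a $p\times p$ matrix function $S(z)$. We study $S$ as a random analytic function on all scales of $|z-\lambda_+|$, from $N^{-2/3}$ to $\infty$. Its limit is $\cA$ on the smallest scale and $\cZ$ on the larger ones. Analyticity at infinity supplies the cancellation for divergent spikes, for which \cite{BDWW} needed $y\neq1$.

For Gaussian entries, $S$ is explicit in terms of a Wishart spectrum. A loop equation, used as in \cite{BMP}, controls that spectrum without losing a factor $N^\varepsilon$. The passage from Herglotz functions to their poles follows \cite{AW,BGS}, and the normalization \eqref{uj} is a matrix form of the one in \cite{BWZ}.

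General entries are compared with Gaussian ones column by column, as in \cite{PY}. Every observable is an even function of a column. Lemma \ref{lem:even} uses this to remove the third moments with crude bounds on derivatives, and that is what lets us reach \eqref{tail}. The same lemma gives the resolvent bounds we need, through an induction on scales modelled on \cite{KY17}, and it controls the largest eigenvalue, through a barrier in the spirit of \cite{SV}. Related estimates for heavy tails appear in \cite{DY,Y19}. The few very large entries are treated as a sparse perturbation, following \cite{LY,DY}.

\section{Inference across the transition}\label{sec:test}

Consider the hypothesis that a unit vector $w$ is orthogonal to all $v_a$ with $d_a>0$. A related test in \cite{BDWW} assumes that all spikes are supercritical and separated. Put $\hat\vartheta_j=\vartheta(\hat d_j)$ if $\mu_j>\lambda_+$, and $\hat\vartheta_j=0$ otherwise.

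\begin{cor}
Suppose that Assumption \ref{asm} and the hypothesis hold. Suppose also that $-2+c\le\kappa_i\le C$ and $\max_i|\kappa_iw(i)|\to0$. Then, for each fixed $j$ and every sequence of spikes,
\[
\frac{M\langle w,\xi_j\rangle^2}{1-\hat\vartheta_j}\longrightarrow\chi_1^2\quad\text{in distribution.}
\]
\end{cor}

\begin{proof}
It suffices to argue along subsequences. Take $v_b=w$ and $d_b=0$. If $j>r_0$, then $\hat\vartheta_j\to0$ in probability and Theorem \ref{thm:edge} applies.

If $j\in\I$, then $\langle w,\xi_j\rangle=\rho_b\vartheta(d)^{1/2}(A_{b\I}Ue_j+o_P(1))$. The limit of $A_{\I\I}$ has a density, so by \eqref{o1} the vector $\pm Ue_j$ is asymptotically a function of $A_{\I\I}$. The entries of $A_{b\I}$ are asymptotically independent Gaussians, independent of $A_{\I\I}$, with variance $d^2/((d^2-y)\fn(d)^2)$. This variance times $\rho_b^2\vartheta(d)$ equals $(1-\vartheta(d))/M$. Finally, $(1-\hat\vartheta_j)/(1-\vartheta(d))\to1$ in probability.
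\end{proof}

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notions}

Let $R(z)=(XX^*-z)^{-1}$. Let $m_1$ and $m_2$ be the Stieltjes transforms of the Marchenko--Pastur laws of $XX^*$ and $X^*X$, and put
\[
s(z)=-zm_2(z),\qquad f(z)=V^*R(z)V-m_1(z)I_p .
\]
We use the parametrization $z=\theta(\sqrt y/t)=\lambda_++\sqrt y(1-t)^2/t$ with $|t|<1$. In it,
\begin{equation}\label{param}
s=1+\sqrt y\,t,\quad zm_1=-1-\frac t{\sqrt y},\quad \frac zs=1+\frac{\sqrt y}t,\quad 1+ym_1=\frac1s,\quad \frac1{m_1}=s-z .
\end{equation}
In particular, $|s|\asymp|zm_1|\asymp1$ when $|z|$ is bounded below. Let $\eta=\operatorname{dist}(z,[0,\infty))$, so that $\|R(z)\|\le1/\eta$. For small constants $c>0$ define
\[
\cD_c=\big\{z:\ |z|\le1/c,\ \eta\ge c\max(|z-\lambda_+|,N^{-2/3})\big\},\qquad
\Psi(z)=\Big(\frac{\eta^{-1/2}+\bar\beta}N\Big)^{1/2}.
\]
On $\cD_c$ we have $|z|\asymp|t|\asymp1$, $|1-t|^2\asymp\eta$, and $|\Im m_1|+|\Im m_2|+|\Im s|\lesssim\sqrt\eta$. Also $N^{-1/2}\lesssim\Psi\lesssim N^{-1/3}$.

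Put $q=N^{-1/100}$. We call $X$ \emph{regular} if it satisfies Assumption \ref{asm}(iii) and each entry is either Gaussian or bounded by $Cq$. We also allow a bounded number of columns of a regular matrix to be zero. In the nonzero columns, $\E|x_{i\nu}|^3\lesssim N^{-3/2}$ and $\E x_{i\nu}^4\lesssim N^{-2}\log N$.

All functions whose expectations we take below are bounded polynomially in $N$ and in the entries. We therefore discard the complements of overwhelming events without comment. Bounds of the form $\prec$ on $\cD_c$ hold simultaneously in $z$, by Lipschitz continuity.

\subsection{The Gaussian case}

We use two published facts about Gaussian $X$. Neither is affected by deleting a bounded number of rows or columns.

\smallskip\noindent(G1) For deterministic unit vectors $u,v$, uniformly on $\cD_c$,
\[
u^*R(z)v-m_1(z)u^*v\prec N^{-1/2}\eta^{-1/4}.
\]
This follows from the isotropic local law \cite[Theorem 2.4]{BEKYY}. That theorem gives the error $(\Im m_1/(N\Im z))^{1/2}+(N\Im z)^{-1}$ for $|z|\asymp1$ and $\Im z\ge N^{-1+\varepsilon}$. Near the negative axis one uses Lipschitz continuity.

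\smallskip\noindent(G2) The variables $\sigma^{-1}N^{2/3}(\lambda_k(XX^*)-\lambda_+)$, $k\ge1$, converge in finite-dimensional distributions to the Airy$_1$ process \cite[Theorem 1.4]{RRV}. Its points are distinct and tend to $-\infty$.

\begin{lem}\label{lem:loop}
Fix $p\ge0$. Let $X_2$ be an $(M-p)\times N$ matrix of independent $\mathcal N(0,1/N)$ entries. Put $Y=X_2^*X_2$ and $\mathsf m=N^{-1}\Tr(Y-z)^{-1}$. Then $\E|\mathsf m-m_2|^2\le C(N\eta)^{-2}$ on $\cD_c$.
\end{lem}

\begin{proof}
Let $\mathcal R=(Y-z)^{-1}$ and $P(m)=zm^2+(z+1-y)m+1$. The roots of $P$ are $m_2$ and $\tilde m=-1/s$. Gaussian integration by parts in $1+z\mathsf m=N^{-1}\sum_{i,\nu}(X_2)_{i\nu}(X_2\mathcal R)_{i\nu}$ gives
\[
\E|P(\mathsf m)|^2=-\E\Big[\Big(\frac pN\mathsf m+\frac{\Tr Y\mathcal R^2}{N^2}\Big)\overline{P(\mathsf m)}\Big]-\frac2{N^3}\E\Big[\overline{P'(\mathsf m)}\Tr Y\mathcal R\overline{\mathcal R}^2\Big].
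\]
Put $\mathsf e=|\mathsf m-m_2|$. By \eqref{param}, $|m_2-\tilde m|\lesssim\sqrt\eta$, so $|P'(\mathsf m)|\lesssim\mathsf e+\sqrt\eta$. Moreover, $N^{-1}\Tr Y|\mathcal R|^2\lesssim(\mathsf e+\sqrt\eta)/\eta$. Indeed, the left side equals $\Im(z\mathsf m)/\Im z$ off the real axis, and it is bounded if $\Re z<0$. By Young's inequality,
\[
\E|P(\mathsf m)|^2\lesssim(N\eta)^{-2}\,\E(\mathsf e+\sqrt\eta)^2 .
\]
If $\Re z\ge0$ and $\Im z>0$, then $\eta\lesssim|\Im t|\,|1-t|$ and $\Im t<0$. Hence $\Im\tilde m\lesssim-\sqrt\eta$, while $\Im\mathsf m>0$. The lower half-plane is symmetric. If $\Re z<0$, then $\Re s\gtrsim1$, so $\Re\tilde m\lesssim-1$, while $\Re\mathsf m>0$. In each case $|\mathsf m-\tilde m|\gtrsim\sqrt\eta$, and therefore $|P(\mathsf m)|\gtrsim\mathsf e(\mathsf e+\sqrt\eta)$. Increasing functions of $\mathsf e$ are positively correlated, so $\E|P(\mathsf m)|^2\gtrsim\E\mathsf e^2\cdot\E(\mathsf e+\sqrt\eta)^2$. The claim follows.
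\end{proof}

\subsection{Auxiliary lemmas}

Let $x$ be a nonzero column of a regular matrix, and let $x^G\sim\mathcal N(0,I_M/N)$ be independent of it. A \emph{test column} $\bar x$ is obtained in two steps. First, each coordinate is taken from $x$ or from $x^G$, according to a deterministic pattern. Then at most two given coordinates are set to arbitrary values in $[-Cq,Cq]$. Bounds for test columns are uniform in these values.

\begin{lem}\label{lem:ld}
Write $\|a\|_\star=q\|a\|_\infty+N^{-1/2}\|a\|$. For a deterministic vector $a$ and a deterministic symmetric matrix $H$,
\[
a^*\bar x\prec\|a\|_\star,\qquad \bar x^*H\bar x-N^{-1}\Tr H\prec\max_k\|He_k\|_\star .
\]
\end{lem}

\begin{proof}
Before coordinates are reset, Bernstein's inequality gives the first bound and controls $\sum_kH_{kk}(\bar x_k^2-1/N)$. The off-diagonal part is a martingale with increments $2\bar x_k\sum_{j<k}H_{kj}\bar x_j$. The inner sums obey the first bound, so Freedman's inequality applies. Resetting two coordinates changes both quantities by no more than the stated bounds.
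\end{proof}

For a function $F$, let $[F]_{ij}$ be the maximum over patterns of $\E\sup|F(\bar x)|$, where the supremum is over the values of coordinates $i$ and $j$. Put $x^{(i)}=(x_1,\dots,x_{i-1},0,x^G_{i+1},\dots,x^G_M)$. Let $\mathcal R_i(u)$ be the remainder of the third-order Taylor polynomial of $u\mapsto F(x^{(i)}+ue_i)$ at $0$.

\begin{lem}\label{lem:even}
Let $F$ be smooth and even, with polynomially bounded derivatives. Then, up to $O(N^{-K})$ for any $K$,
\[
\E F(x)-\E F(x^G)=\sum_i\E\big[\mathcal R_i(x_i)-\mathcal R_i(x_i^G)\big]+O\Big(N^{-3}\sum_{i\ne j}[\partial_i^3\partial_j^3F]_{ij}\Big).
\]
\end{lem}

\begin{proof}
Replace the coordinates one at a time. The first two moments match. Apart from the remainders, this leaves $\frac16\sum_i\E x_i^3\,\E\partial_i^3F(x^{(i)})$. The function $\partial_i^3F$ is odd, so its expectation vanishes if $x_1,\dots,x_{i-1}$ are also replaced by Gaussians. Replacing $x_j$ costs $O(N^{-3/2}[\partial_i^3\partial_j^3F]_{ij})$, because two moments match.
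\end{proof}

\section{Green function representation}\label{sec:green}

Let the columns of $V_\perp$ complete those of $V$ to an orthonormal basis. Put $X_1=V^*X$, $X_2=V_\perp^*X$, $Y=X_2^*X_2$ and $\Sigma_p=I_p+D$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $Y$, with orthonormal eigenvectors $\phi_k$, and let $g_k^N=\sqrt NX_1\phi_k$. Note that $\lambda_1\le\lambda_1(XX^*)$. Define
\[
S(z)=zX_1(z-Y)^{-1}X_1^*,\qquad \mathcal M(z)=z-\Sigma_p^{1/2}S(z)\Sigma_p^{1/2},\qquad \pi_j=V^*\xi_j .
\]

\begin{lem}\label{lem:rep}
(i) $V^*R(z)V=(S(z)-z)^{-1}$.

(ii) If $z>0$ is not an eigenvalue of $Y$, then $\#\{j:\mu_j>z\}=\#\{k:\lambda_k>z\}+n_+(-\mathcal M(z))$.

(iii) For $\mu_j>0$, the vectors $\psi_j=\mu_j^{-1/2}X^*\Sigma^{1/2}\xi_j$ are orthonormal, and
\begin{equation}\label{psi}
(\mu_j-Y)\psi_j=\sqrt{\mu_j}\,X_1^*\Sigma_p^{1/2}\pi_j,\qquad \Sigma_p^{1/2}X_1\psi_j=\sqrt{\mu_j}\,\pi_j .
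\end{equation}
If $\mu_j,\mu_k>0$ are not eigenvalues of $Y$, then $\mathcal M(\mu_j)\pi_j=0$ and $\pi_j^*\mathcal M[\mu_j,\mu_k]\pi_k=\delta_{jk}$.
\end{lem}

\begin{proof}
In the basis $(V,V_\perp)$, the Schur complement of the block $X_2X_2^*-z$ in $Q-z$ is $-\mathcal M(z)$. Taking $D=0$ gives (i), and additivity of inertia gives (ii).

The $\psi_j$ are eigenvectors of $X^*\Sigma X=Y+X_1^*\Sigma_pX_1$, and $\Sigma^{1/2}X\psi_j=\sqrt{\mu_j}\xi_j$. This gives \eqref{psi}. Eliminating $\psi_j$ gives $\mathcal M(\mu_j)\pi_j=0$ and
\[
\delta_{jk}=\psi_j^*\psi_k=\sqrt{\mu_j\mu_k}\;\pi_j^*(\mathcal M/z)[\mu_j,\mu_k]\pi_k .
\]
The product rule for divided differences and $\mathcal M(\mu_k)\pi_k=0$ finish the proof.
\end{proof}

For the outliers, we put $z=\theta(e)$ and $\cZ_N(e)=\sqrt N\,(S(z)/s(z)-I_p)$. By \eqref{param},
\begin{equation}\label{T}
\mathcal M(\theta(e))=s\,\mathcal T(e),\qquad \mathcal T(e)=e-D-N^{-1/2}\Sigma_p^{1/2}\cZ_N(e)\Sigma_p^{1/2}.
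\end{equation}
Given $d>\sqrt y$, let $t_0=\sqrt y/d$. We rescale near $d$ by
\[
\mathcal Y_{N,d}(\upsilon)=\fn(d)^{-1}\cZ_N(\sqrt y/t),\qquad t=t_0+(1-t_0)\upsilon .
\]
The function $\mathcal Y_d$ is defined in the same way from $\cZ$.

For the edge, we put $z=\lambda_++\sigma N^{-2/3}\zeta$ and $\lambda_k=\lambda_++\sigma N^{-2/3}\fa_k^N$. Define
\[
\ft_N(\zeta)=\sum_k\frac1{\zeta-\fa_k^N}-\frac{\sigma N^{1/3}}{1+\sqrt y},\qquad
\cA_N(\zeta)=\sum_k\frac{g_k^Ng_k^{N*}}{\zeta-\fa_k^N}-\frac{\sigma N^{1/3}}{1+\sqrt y}I_p .
\]
With $\Omega_N=\diag(\omega_a)_{a\le p}$,
\begin{equation}\label{edgeM}
-\mathcal M(z)=\frac z{\sigma N^{1/3}}\,\Sigma_p^{1/2}\big(\cA_N(\zeta)+\Omega_N\big)\Sigma_p^{1/2}.
\end{equation}

\begin{prop}\label{prop}
Suppose that Assumption \ref{asm} holds.

(i) $\lambda_1(XX^*)\le\lambda_++O_P(N^{-2/3})$.

(ii) There is $c_0>0$ such that, for each $a\le r_0$, the function $\mathcal Y_{N,d_a}$ is analytic on $|\upsilon|\le c_0$ with probability tending to one. Its supremum there is $O_P(1)$.

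(iii) Jointly for $a\le r_0$ and finitely many $\zeta$ with $\Im\zeta>0$,
\[
\big(\mathcal Y_{N,d_a}(0),\mathcal Y_{N,d_a}'(0),\ft_N(\zeta),\cA_N(\zeta)\big)\simeq\big(\mathcal Y_{d_a}(0),\mathcal Y_{d_a}'(0),\ft(\zeta),\cA(\zeta)\big),
\]
where $\cZ$ is independent of $(\ft,\cA)$.
\end{prop}

\section{Proof of Theorems \ref{thm:out} and \ref{thm:edge}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:out}]
Put $A(e)=\cZ_N(e)/\fn(d)$, $A=A(d)$ and $B=d^2(\vartheta A)'(d)$. Let $\epsilon=\ell/(d(d-\sqrt y))$, which tends to zero. We have
\[
\vartheta(d)\asymp(d-\sqrt y)/d,\qquad \vartheta'(d)\asymp d^{-2},\qquad \vartheta''(d)=O(d^{-3}),\qquad \epsilon\,\vartheta(d)\asymp\ell/d^2 .
\]
At $e=d$ we have $\partial\upsilon/\partial e=-\sqrt y/(d(d-\sqrt y))$. Thus Proposition \ref{prop}(iii) gives \eqref{o4}. By Proposition \ref{prop}(ii) and Cauchy's estimates, for fixed $K$ and uniformly in $e,e'\in[d-K\ell,d+K\ell]$,
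\begin{equation}\label{freeze}
A(e)=A+o_P(1),\qquad \ell A[e,e']=\ell A'(d)+o_P(\epsilon),\qquad \ell A'(d)=O_P(\epsilon).
\end{equation}

Let $\Lambda=(1+d)^{-1/2}\Sigma_p^{1/2}$, so that $\mathcal T(e)=e-D-\ell\Lambda A(e)\Lambda$. For $a\in\I$ we have $\Lambda_a\to1$. For $b\in\I^c$,
\begin{equation}\label{small}
\Lambda_b|\rho_b|=\frac{\ell\Lambda_b^2}{|d-d_b|}\to0,\qquad \rho_b\to0 .
\end{equation}
If $\Lambda_b^2\le2$, the first limit follows from the definition of a cluster. Otherwise the quantity is at most $2\ell/(1+d)$. The second limit follows because $\rho_b^2=\Lambda_b|\rho_b|\cdot\ell/|d-d_b|$.

Take $e=d\pm K\ell$. By Proposition \ref{prop}(i), $\theta(e)>\lambda_1$ with probability tending to one. By Lemma \ref{lem:rep}(ii), the number of $\mu_j>\theta(e)$ is then
\[
n_+\big(\ell^{-1}\Lambda^{-2}(D-e)+A(e)\big).
\]
For large $K$, the diagonal matrix dominates with probability close to one, so this number is $\#\{a:d_a>e\}$. Hence $\hat d_j=d+O_P(\ell)$ for $j\in\I$.

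Since $\theta'/s=\vartheta$, Lemma \ref{lem:rep}(iii) and \eqref{T} give, for $j,k\in\I$,
\begin{equation}\label{two}
(\hat d_j-D)\pi_j=\ell\Lambda A(\hat d_j)\Lambda\pi_j,\qquad
\pi_j^*\pi_k-\ell\,(\Lambda\pi_j)^*A[\hat d_j,\hat d_k]\Lambda\pi_k=\vartheta(\hat d_j)\delta_{jk}.
\end{equation}
Row $b\in\I^c$ of the first equation reads $\pi_j(b)=\rho_b(1+o_P(1))(A(\hat d_j)\Lambda\pi_j)(b)$. Let $\pi_{j,\I}$ be the restriction of $\pi_j$ to $\I$. By \eqref{small}, $\Lambda\pi_j=\pi_{j,\I}+o_P(\|\pi_{j,\I}\|)$. Therefore
\begin{equation}\label{rows}
\begin{aligned}
\pi_j(b)&=\rho_b\big(A_{b\I}\pi_{j,\I}+o_P(\|\pi_{j,\I}\|)\big),\\
(\hat d_j-D_\I)\pi_{j,\I}&=\ell\big(A_{\I\I}\pi_{j,\I}+o_P(\|\pi_{j,\I}\|)\big).
\end{aligned}
\end{equation}
The second equation in \eqref{two} now gives $\Xi_\I^*\Xi_\I=\vartheta(d)(I+o_P(1))$. So $\Xi_\I$ is invertible and $\Pi=\vartheta(d)(I+o_P(1))$. Multiply the matrix forms of \eqref{rows} by $\Xi_\I^{-1}$ on the right. Since $\hat D-d=O_P(\ell)$, this yields \eqref{o2} and \eqref{o1}.

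Finally, \eqref{freeze} and \eqref{two} give
\[
\Xi_\I^*\big(I+L^*L-\ell A_{\I\I}'(d)\big)\Xi_\I=\vartheta(\hat D)+o_P(\ell/d^2).
\]
Conjugate by $U$. The left side becomes
\[
\Pi+\vartheta(d)\big(L^*L-\ell A'_{\I\I}(d)\big)+o_P\big(\ell/d^2+\vartheta(d)\|\rho\|^2\big).
\]
By \eqref{o1} and Taylor's formula, the right side becomes $\vartheta(D_\I)+\ell\vartheta'(d)A_{\I\I}+o_P(\ell/d^2)$. This is \eqref{o3}.
\end{proof}

\begin{lem}\label{lem:roots}
Let $\C\ne\emptyset$ and $\mathcal B=\cA_{\C\C}+\Omega$. Almost surely, every $\fa_k$ is a pole of $\det\mathcal B$, and the real zeros of $\det\mathcal B$ form a sequence $\fb_1>\fb_2>\cdots$ with one-dimensional kernels. For real $\zeta$ that is neither a pole nor a zero,
\begin{equation}\label{count}
\#\{j:\fb_j>\zeta\}=\#\{k:\fa_k>\zeta\}+n_+(\mathcal B(\zeta)).
\end{equation}
\end{lem}

\begin{proof}
Condition on $(\fa_k)$, and restrict the $g_k$ to the coordinates in $\C$. The derivative $\mathcal B'=-\sum_kg_kg_k^*/(\zeta-\fa_k)^2$ is negative definite. So there are finitely many zeros between consecutive poles. As $\zeta$ decreases through a zero, $n_+(\mathcal B)$ grows by the dimension of the kernel.

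Let $\mathcal B_n=\mathcal B-\sum_{k\le n}g_kg_k^*/(\zeta-\fa_k)$. This function is independent of $g_n$, and it is singular at only countably many real points. At each of them, $g_n$ almost surely lies outside the range, so the corank of $\mathcal B_{n-1}$ is smaller by one. At all other real points that are not poles, the corank of $\mathcal B_{n-1}$ is at most one. Descending from $n=|\C|$ shows that all kernels of $\mathcal B$ have dimension at most one.

Near $\fa_k$, write $\mathcal B=g_kg_k^*/(\zeta-\fa_k)+H(\zeta)$, where $H$ is analytic and independent of $g_k$. The determinant of $H(\fa_k)$ is a nonzero polynomial in any $|\C|$ of the other vectors $g_l$, so it is almost surely nonzero. Hence $g_k^*\operatorname{adj}(H(\fa_k))g_k\ne0$ almost surely. Thus $\fa_k$ is a pole of $\det\mathcal B$, and the compression of $H(\fa_k)$ to $g_k^\perp$ is invertible. It follows that $n_+(\mathcal B)$ drops by exactly one as $\zeta$ decreases through $\fa_k$. The right side of \eqref{count} therefore has no jump there.

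It remains to see that $\mathcal B(\zeta)$ is negative definite for large $\zeta$. Fix $\zeta_0>\fa_1$. As $\zeta\to+\infty$, the difference $\mathcal B(\zeta_0)-\mathcal B(\zeta)$ increases to $\sum_kg_kg_k^*/(\zeta_0-\fa_k)$. The partial sums of this series are $\sum_k(\zeta_0-\fa_k)^{-1}I+O(1)$. They diverge, since $\sum_kT/(T^2+\fa_k^2)=|\Im\ft(\ii T)|$ is unbounded by \eqref{airy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
By Proposition \ref{prop} and Skorokhod's theorem, we may assume the following along a subsequence, almost surely. The pair $(\ft_N,\cA_N)$ converges to $(\ft,\cA)$ on a dense subset of the upper half-plane, $\fa_1^N$ is bounded above, and the outlier variables converge to a limit independent of $(\ft,\cA)$.

The functions $-\ft_N$ and $-\cA_N$ are Herglotz, so their representing measures converge vaguely. The first measure counts the points $\fa_k^N$, and its limit is simple. Hence $\fa_k^N\to\fa_k$ and $g_k^Ng_k^{N*}\to g_kg_k^*$ for each $k$. Away from the poles, $\|\cA_N(\zeta)-\cA_N(\ii)\|$ is locally bounded by a multiple of $\|\Im\cA_N(\ii)\|$. By Montel's theorem, $\cA_N\to\cA$ locally uniformly there. The same holds near $\fa_k$ after the $k$th pole is subtracted.

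Write $\mu_{r_0+j}=\lambda_++\sigma N^{-2/3}\zeta_j^N$. Fix a real $\zeta$ that is neither a pole nor a zero. The entries $\omega_b$ with $b\notin\C$ diverge, and $r_0$ of them are positive. So, for large $N$,
\[
n_+(\cA_N(\zeta)+\Omega_N)=r_0+n_+(\cA_{\C\C}(\zeta)+\Omega),
\]
where the last term is zero if $\C=\emptyset$. Lemma \ref{lem:rep}(ii), \eqref{edgeM} and \eqref{count} give $\zeta_j^N\to\fb_j$.

Fix $j$. Put $u=\sigma^{-1}N^{1/6}\sqrt{\mu_{r_0+j}}\,\Sigma_p^{1/2}\pi_{r_0+j}$ and $\alpha_k=\phi_k^*\psi_{r_0+j}$. Then \eqref{psi} becomes
\begin{equation}\label{edgeeq}
(\zeta_j^N-\fa_k^N)\alpha_k=g_k^{N*}u,\qquad \sum_k\alpha_kg_k^N=\Big(\frac{\sigma N^{1/3}}{1+\sqrt y}-\Omega_N\Big)u,\qquad \sum_k\alpha_k^2=1 .
\end{equation}
Up to factors tending to one, the normalized components in the theorem are $u(a)$ for $a\in\C$ and $\omega_bu(b)$ for $b\notin\C$.

Suppose that $\C\neq\emptyset$. Then $\fb_j$ is not a pole, and \eqref{edgeeq} gives
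\[
(\cA_N(\zeta_j^N)+\Omega_N)u=0,\qquad -u^*\cA_N'(\zeta_j^N)u=1 .
\]
Since $\cA'(\fb_j)$ is negative definite, $u$ is bounded. Hence $u(b)\to0$ for $b\notin\C$. Up to a common sign, $u_\C\to u_j$ and
\[
\omega_bu(b)\to-\cA_{b\C}(\fb_j)u_j=-\sum_kg_k(b)\alpha_k^{(j)},\qquad \alpha_k^{(j)}=\frac{g_{k,\C}^*u_j}{\fb_j-\fa_k}.
\]
By \eqref{uj}, $\sum_k\alpha_k^{(j)}\alpha_k^{(j')}=-u_j^*\cA_{\C\C}[\fb_j,\fb_{j'}]u_{j'}=\delta_{jj'}$. The $g_k(b)$ with $b\notin\C$ are independent of all $\fa_k$ and $g_{k,\C}$. Conditionally on these, the limits are therefore independent standard Gaussians.

Suppose that $\C=\emptyset$. Let $H_N$ be $\cA_N$ with its $j$th pole subtracted. Then \eqref{edgeeq} gives
\[
(H_N(\zeta_j^N)+\Omega_N)u=-\alpha_jg_j^N,\qquad \alpha_j^2-u^*H_N'(\zeta_j^N)u=1 .
\]
Here $H_N$ and $H_N'$ are bounded near $\fa_j$, and $\Omega_N^{-1}\to0$. Hence $u\to0$, $\alpha_j^2\to1$, and $\Omega_Nu\to g_j$ up to sign.

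In both cases the limits are functions of $(\ft,\cA)$ and of independent signs. This gives the independence from the outliers.
\end{proof}

\appendix
\section{Comparison with the Gaussian matrix}\label{app:A}

\subsection{Resolvent bounds}

\begin{lem}\label{lem:apriori}
There is $\delta>0$ such that, for regular $X$ and deterministic real unit vectors $u,v$, uniformly on $\cD_c$,
\begin{equation}\label{ap}
u^*Rv-m_1u^*v\prec N^{-\delta},\qquad \|Ru\|^2\prec\eta^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
We prove \eqref{ap} for $\eta\ge N^{-k\delta}$ by induction on $k\ge1$, simultaneously for all $c$ and all regular matrices. The second bound is trivial if $\Re z<0$. Otherwise $\|Ru\|^2=|\Im u^*Ru|/\eta$. So it suffices to prove $\mathsf f\prec1$, where $\mathsf f$ is the real or imaginary part of $N^\delta(u^*Rv-m_1u^*v)$, or $\mathsf f=\eta^{-1/2}\Im u^*Ru$. For Gaussian $X$ this holds by (G1).

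We replace the nonzero columns by Gaussian ones, one at a time. At a given step, let $R$ be the resolvent of the matrix with the current column set to zero. Let $x$ be a test column, and put $\varpi=(1+x^*Rx)^{-1}$. We first claim that
\begin{equation}\label{crude}
u^*Rv\prec N^{2\delta},\qquad \|Ru\|^2\prec N^{2\delta}\eta^{-1/2},\qquad \varpi\prec N^\delta
\end{equation}
for all deterministic unit vectors $u,v$.

Note that $-\varpi/z$ is a diagonal entry of the $N\times N$ resolvent of the matrix with column $x$. So \eqref{crude} is immediate if $\eta\ge N^{-\delta}$. Otherwise assume $\Im z>0$, and apply the induction hypothesis at $z'=\Re z+\ii N^\delta\eta$. We have $\|R(z)u\|\le N^\delta\|R(z')u\|$, and the resolvent identity gives the first bound. By Lemma \ref{lem:ld} and \eqref{param}, $\varpi(z')=s(z')+o(1)$ overwhelmingly. A Stieltjes transform of a positive measure satisfies $|\partial_\eta\log m|\le1/\eta$, which gives the third bound.

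From \eqref{crude}, $u^*(\Im R)v\prec N^{2\delta}\eta^{1/2}$. Apply Lemma \ref{lem:ld} to $R$ and to $\Im R$, using $N\eta^{3/2}\gtrsim1$. We find $u^*Rx\prec N^{2\delta}q$. We also find that each of
\begin{equation}\label{factors}
u^*Rx,\quad v^*Rx,\quad (Ru)_i,\quad (Rv)_i,\quad (Rx)_i,\quad R_{ij},\quad \varpi
\end{equation}
is $\prec N^{2\delta}$, with imaginary part $\prec N^{4\delta}\eta^{1/2}$.

By the Sherman--Morrison formula, inserting the column $x$ changes $u^*Rv$ by $-\varpi\,(u^*Rx)(v^*Rx)$. Its derivatives in $x_i$ and $x_j$ are sums of products of factors of the types \eqref{factors}. Each product has one factor containing $u$ and one containing $v$. The imaginary part of a product is bounded by a sum of terms in which one factor is replaced by its imaginary part, so at least one of these two factors remains.

Put $\varrho_i=|(Ru)_i|+|(Rv)_i|$. For derivatives $\partial$ in $x_i,x_j$ of orders one to six, we obtain
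\[
\mathsf f(x)-\mathsf f(0)\prec N^{C\delta}q,\qquad \partial\mathsf f\prec N^{C\delta}(q+\varrho_i+\varrho_j),\qquad \sum_i\varrho_i\prec N^{2/3+\delta},
\]
where $C$ is an absolute constant. Choose $\delta$ small. For any fixed $n$, the even function $F=(1+\mathsf f^2)^n$ then satisfies $F(x)\asymp F(0)$ overwhelmingly. Moreover,
\[
\partial F\prec N^{C'\delta}(q+\varrho_i+\varrho_j)F(0),
\]
with $C'$ independent of $n$.

Condition on the other columns and apply Lemma \ref{lem:even}, bounding the remainders by fourth derivatives. If $\delta$ is small enough, independently of $n$, the replacement changes the expectation of $F$ by at most $F(0)/N$, up to a negligible term. Thus one step multiplies $\E F$ by at most $1+C_n/N$, up to $O(N^{-K})$. Hence $\E F(X)\le C_n\E F(X^G)+1\prec1$. Markov's inequality, with $n$ arbitrary, completes the induction.
\end{proof}

\subsection{The comparison}

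Let $X$ satisfy Assumption \ref{asm}. Write $x_{i\nu}=(1-\chi_{i\nu})x'_{i\nu}+\chi_{i\nu}x''_{i\nu}$ with independent variables as follows. The laws of $x'_{i\nu}$ and $x''_{i\nu}$ are those of $x_{i\nu}$ conditioned on $|x_{i\nu}|\le q$ and on $|x_{i\nu}|>q$. The variable $\chi_{i\nu}$ is Bernoulli with mean $\PP(|x_{i\nu}|>q)\lesssim N^{-2}q^{-4}$. By \eqref{tail},
\begin{equation}\label{shift}
\E x'_{i\nu}=O(N^{-2}q^{-3}),\qquad N\operatorname{Var}x'_{i\nu}=1+O(N^{-1}q^{-2}).
\end{equation}
Let $\tilde X$ have entries $(x'_{i\nu}-\E x'_{i\nu})/(N\operatorname{Var}x'_{i\nu})^{1/2}$. It is regular, and its truncated fourth moments are $\beta_{i\nu}+o(1)$ uniformly. Let $X^{[\nu]}$ consist of the first $\nu$ columns of $\tilde X$ followed by Gaussian columns.

Fix $n$ and points $z_1,\dots,z_n\in\cD_c$. Let $\bff$ be the real vector that lists the real and imaginary parts of
\[
\Psi(z_l)^{-1}f(z_l),\qquad N^{-2/3}\big(\Tr R(z_l)-Mm_1(z_l)\big),\qquad l\le n .
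\]
Let $\mathcal Q_i$ be the deterministic vector formed in the same way from $-\Psi(z_l)^{-1}s(z_l)m_1(z_l)^2V^*e_ie_i^*V$ and $0$. The definition of $\Psi$ gives
\begin{equation}\label{Qsum}
\sum_i|\mathcal Q_i|^2\lesssim N,\qquad \sum_{i,\nu}|\beta_{i\nu}-3|\,|\mathcal Q_i|^2\lesssim N^2 .
\end{equation}

\begin{lem}\label{lem:comp}
Let $h$ be smooth, with all derivatives of positive order bounded. Uniformly in $\nu$ and in the points $z_l$,
\[
\E h(\bff(X^{[\nu]}))-\E h(\bff(X^{[\nu-1]}))=\frac1{2N^2}\sum_i(\beta_{i\nu}-3)\,\E h''(\bff(X^{[\nu-1]}))[\mathcal Q_i,\mathcal Q_i]+o(N^{-1}).
\]
\end{lem}

\begin{proof}
Condition on all columns except the $\nu$th, which we call $x$. Let $R_l$ and $\bff_0$ be the values of $R(z_l)$ and $\bff$ at $x=0$. Put
\[
a_i=\big(\Psi(z_l)^{-1/2}V^*R_le_i,\ N^{-1/3}R_le_i\big)_{l\le n},\qquad \tau=\sum_ix_ia_i,\qquad b=\big(x^*R_lx-ym_1(z_l)\big)_{l\le n}.
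\]
Write $\tau=(\tau_l,\tau_l')_{l\le n}$. By the Sherman--Morrison formula, $\bff=\bff_0+\mathcal Q(\tau,b)$, where $\mathcal Q$ has components
\[
-\frac{\tau_l\tau_l^*}{s(z_l)^{-1}+b_l},\qquad -\frac{\tau_l'^*\tau_l'}{s(z_l)^{-1}+b_l}.
\]
Let $a_i^0=(\Psi(z_l)^{-1/2}m_1(z_l)V^*e_i,0)_{l\le n}$, so that $\mathcal Q(a_i^0,0)=\mathcal Q_i$. Lemma \ref{lem:apriori} gives
\begin{equation}\label{asum}
\sum_i|a_i|^2\prec N^{2/3},\qquad \sum_i|a_i-a_i^0|^4\prec N^{1-2\delta},\qquad \sum_i|a_i^0|^k\lesssim N^{k/4}\quad(k\ge2).
\end{equation}
Consequently $\sum|a_i|^4\lesssim N$ and $\sum|a_i|^5\lesssim N^{5/4}$ overwhelmingly. With $\alpha_i=|a_i|^2+|a_i|^3$, we also have $\sum\alpha_i\prec N^{5/6}$ and $\E|\tau|^2\prec N^{-1/3}$. For test columns, Lemma \ref{lem:ld} gives $|b|\prec N^{-\delta}$ and $\|R_l\bar x\|_\infty\prec q$.

Define
\[
\mathsf r_i=|x_ia_i|^5\,\one_{|x_i|\le N^{-1/4}}+\min\{|x_ia_i|^3,|x_ia_i|^4\}\,\one_{|x_i|>N^{-1/4}} .
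\]
By \eqref{tail}, $\E|x_i|^5\one_{|x_i|\le N^{-1/4}}=o(N^{-9/4})$ and $\E|x_i|^3\one_{|x_i|>N^{-1/4}}=o(N^{-7/4})$. The minimum is at most $C|x_ia_i^0|^3+Cx_i^4|a_i-a_i^0|^4$. Hence \eqref{asum} yields
\begin{equation}\label{rsum}
\sum_i\E\mathsf r_i=o(N^{-1}).
\end{equation}
This bound, and the estimates below, also hold for the Gaussian column.

\emph{Step 1: a cutoff.} Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a small constant $c_1$, put
\[
\Phi(\tau,b)=h\big(\bff_0+\chi(|\tau|^2)\chi(|b|^2/c_1)\mathcal Q(\tau,b)\big),\qquad F(x)=\Phi(\tau(x),b(x)).
\]
Overwhelmingly, $|h(\bff)-F|\lesssim|\tau|^2\one_{|\tau|>1}$. Split $\tau=\tau^<+\tau^>$ according to whether $|x_ia_i|\le1$. Then $|\tau|^2\one_{|\tau|>1}\lesssim|\tau^<|^8+|\tau^>|^2$. We have $\E|\tau^>|^2\lesssim\sum\E\mathsf r_i$ and $|\E\tau^<|=|\E\tau^>|\le\sum\E\mathsf r_i$. Rosenthal's inequality in Hilbert space gives
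\[
\E|\tau^<|^8\lesssim(\E|\tau|^2)^4+\sum_i\E\mathsf r_i=o(N^{-1}).
\]
So we may replace $h(\bff)$ by the even function $F$.

\emph{Step 2: derivatives.} All derivatives of $\Phi$ of positive order are bounded, independently of the dimension. The function $\Phi$ is even in $\tau$, and $\Phi(0,b)$ is constant. Therefore a derivative of positive order that contains $k\le2$ differentiations in $\tau$ is $O(|\tau|^{2-k})$. Also $\partial_i\tau=a_i$, while $\partial_ib=2(R_lx)_i$ and $\partial_i\partial_jb=2(R_l)_{ij}$ are bounded on test columns. The chain rule gives
\begin{gather*}
|\partial_i^3F|\lesssim(1+|a_i|)^3,\qquad \partial_i^4F=\mathrm D_\tau^4\Phi(\tau,b)[a_i]+O(|\tau|^2+\alpha_i),\\
|\partial_i^3\partial_j^3F|\lesssim|\tau|^2+\alpha_i+\alpha_j+\alpha_i\alpha_j ,
\end{gather*}
where $\mathrm D^4_\tau\Phi[a]$ is the fourth derivative in direction $a$. The last term in Lemma \ref{lem:even} is thus $\prec N^{-7/6}$.

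\emph{Step 3: remainders.} Let $\tau^{(i)}=\tau(x^{(i)})$, which is independent of $x_i$. If $|x_i|>N^{-1/4}$ and $|x_ia_i|>1$, then $|a_i|>1$, and the bound on $\partial_i^3F$ gives $|\mathcal R_i(x_i)|\lesssim|x_ia_i|^3$. In all other cases we use the formula for $\partial_i^4F$, together with $\mathrm D_\tau^4\Phi(\tau,b)=\mathrm D_\tau^4\Phi(0,0)+O(|\tau|+|b|)$. Overwhelmingly,
\begin{align*}
\mathcal R_i(x_i)={}&\frac{x_i^4}{24}\one_{|x_i|\le N^{-1/4}}\,\mathrm D_\tau^4\Phi(0,0)[a_i]\\
&+O\Big(\mathsf r_i+x_i^4\big(|\tau^{(i)}|^2+\alpha_i\big)+x_i^4|a_i|^4\big(|\tau^{(i)}|+N^{-\delta/2}\big)\Big).
\end{align*}
By \eqref{asum} and \eqref{rsum}, the expected errors sum to $o(N^{-1})$. By \eqref{tail}, $\E x_i^4\one_{|x_i|\le N^{-1/4}}=N^{-2}(\beta_{i\nu}+o(1))$. For the Gaussian column this moment is $N^{-2}(3+o(1))$. H\"older's inequality and \eqref{asum} allow us to replace $a_i$ by $a_i^0$, and
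\[
\tfrac1{24}\mathrm D_\tau^4\Phi(0,0)[a_i^0]=\tfrac12h''(\bff_0)[\mathcal Q_i,\mathcal Q_i].
\]
Finally, $\E|\bff(X^{[\nu-1]})-\bff_0|\prec N^{-1/3}$, so $\bff_0$ may be replaced by $\bff(X^{[\nu-1]})$.
\end{proof}

\begin{lem}\label{lem:top}
$\lambda_1(\tilde X\tilde X^*)\le\lambda_++O_P(N^{-2/3})$.
\end{lem}

\begin{proof}
Let $E=\lambda_++KN^{-2/3}$ and $z_0=E+\ii N^{-2/3}$. For a matrix $X$, put $u_k=N^{2/3}(E-\lambda_k(XX^*))$. If $u_1>0$, define
\[
\mathsf f=\sum_k\frac1{u_k(1+u_k^2)}=N^{-2/3}\Re\Tr\big(R(z_0)-R(E)\big),
\]
and otherwise put $\mathsf f=\infty$. Filling in a zero column can only increase $\mathsf f$. We compare the expectations of $\chi(\mathsf f)$, with $\chi$ as in Step 1, for $X^{[\nu]}$ and $X^{[\nu-1]}$.

Set the $\nu$th column to zero. If then $\mathsf f\ge2$, both conditional expectations vanish. Otherwise $\|R(E)\|\lesssim N^{2/3}$. The resolvent identity gives
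\[
\|R(E)u\|\lesssim\|R(z_0)u\|,\qquad u^*(R(E)-R(z_0))v\prec N^{-1/3}.
\]
So \eqref{ap} holds at $E$, with $N^{-2/3}$ in place of $\eta$. Overwhelmingly, $1+x^*R(E)x=1/s(E)+o(1)>0$. This means that the largest eigenvalue stays below $E$ when $x$ is inserted. The proof of Lemma \ref{lem:comp} now applies to the traces at $z_0$ and $E$. For these $\mathcal Q_i=0$, so the step costs $o(N^{-1})$. Hence
\[
\PP\big(\lambda_1(\tilde X\tilde X^*)<E\big)\ge\PP\big(\mathsf f(X^G)\le1\big)-o(1).
\]

For Gaussian $X$, (G2) shows that $u_1\ge K/2$ with probability close to one if $K$ is large. On that event,
\[
\mathsf f\le10K^{-2}N^{-2/3}\Im\Tr R(E+\ii KN^{-2/3}).
\]
The right side has expectation $O(K^{-3/2})$ for large $N$, by Lemma \ref{lem:loop} with $p=0$. Let $K\to\infty$.
\end{proof}

\subsection{The large entries}

\begin{lem}\label{lem:large}
Proposition \ref{prop}(i) holds. Moreover, with probability $1-o(1)$, for all $z\in\cD_c$,
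\[
\|f(z)-\tilde f(z)\|\le q^{-6}\Psi(z)^2,\qquad |\Tr R(z)-\Tr\tilde R(z)|\le q^{-6}\eta^{-1/2},
\]
where the tilde refers to $\tilde X$.
\end{lem}

\begin{proof}
We use the linearization
\[
G(z)=\begin{pmatrix}-I&X\\X^*&-z\end{pmatrix}^{-1}=\begin{pmatrix}zR&RX\\X^*R&(X^*X-z)^{-1}\end{pmatrix},\qquad \|G\|\lesssim1/\eta .
\]
Apply Lemma \ref{lem:apriori} to $\tilde X$ and to its rescaled transpose. Since $\|X^*Ru\|^2\le\|Ru\|+|z|\|Ru\|^2$, we find that for $\tilde X$ the diagonal entries of $G$ are overwhelmingly bounded, and $\|Gu\|^2\prec\eta^{-1/2}$ for deterministic unit $u$.

By \eqref{shift} and the matrix Bernstein inequality, $\|X'-\tilde X\|\prec N^{-1}q^{-3}$. The resolvent identity shows that $G'=G(X')$ satisfies the same bounds. It also shows that each $u^*Gv$ changes by $\prec q^{-3}N^{-1}\eta^{-1/2}$, which is within the claimed errors. By Weyl's inequality, Lemma \ref{lem:top} holds for $X'$.

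Let $\mathcal J$ be the set of row and column indices of the entries with $\chi_{i\nu}=1$. It is independent of $X'$. For indices $a\ne b$,
\[
\PP(a\in\mathcal J)\lesssim N^{-1}q^{-4},\qquad \PP(a,b\in\mathcal J)\lesssim N^{-2}q^{-8}.
\]
With probability $1-o(1)$, we have $|\mathcal J|\le q^{-5}$, and no two of these entries share a row or a column. Condition \eqref{tail} gives $\max|x_{i\nu}|=o_P(1)$. So the symmetric linearization $\Delta$ of $X-X'$ is supported on $\mathcal J\times\mathcal J$ and has norm $o_P(1)$.

Averaging over $\mathcal J$ gives
\[
\E_{\mathcal J}\sum_{a\in\mathcal J}|(G'u)_a|^2\prec q^{-4}N^{-1}\eta^{-1/2},\qquad
\E_{\mathcal J}\sum_{a\ne b\in\mathcal J}|G'_{ab}|^2\prec q^{-8}N^{-1}\eta^{-1/2}.
\]
The two sums are subharmonic in $z$. Each is therefore bounded by its mean over a disc of radius $\asymp\eta$ inside $\cD_{c/2}$. Since $\int_{\cD_{c/2}}\eta^{-2}\,\mathrm dA\lesssim\log N$, Markov's inequality gives both bounds simultaneously on $\cD_c$, with probability $1-o(1)$, at the price of a factor $q^{-1}$. In particular $\|G'_{\mathcal J\mathcal J}\|\le C$. The two estimates of the lemma now follow from
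\[
G-G'=-G'_{\cdot\mathcal J}\,(I+\Delta G'_{\mathcal J\mathcal J})^{-1}\Delta\,G'_{\mathcal J\cdot}.
\]
For the trace we use $\sum_{a\in\mathcal J}\|G'e_a\|^2\prec q^{-5}\eta^{-1/2}$.

Finally, let $E$ and $z_0$ be as in Lemma \ref{lem:top}, and suppose that $\lambda_1(X'X'^*)\le E-N^{-2/3}$. As in that lemma, the entries of $G'(E)-G'(z_0)$ are $\prec N^{-1/3}$, so $\|G'_{\mathcal J\mathcal J}(E)\|\le C$. Then $I+\varrho\Delta G'_{\mathcal J\mathcal J}(E)$ is invertible for all $\varrho\in[0,1]$. Thus no eigenvalue crosses $E$ on the segment from $X'$ to $X$, and $\lambda_1(XX^*)<E$.
\end{proof}

\section{Proof of Proposition \ref{prop}}\label{app:B}

Part (i) is contained in Lemma \ref{lem:large}. For $d=d_a$ with $a\le r_0$, put $\eta_0=(1-t_0)^2$. Then $\eta_0\gg N^{-2/3}$ and $\fn(d)^2\asymp\eta_0^{-1/2}+\bar\beta$.

Take $c_0$ small. From $z-\lambda_+=\sqrt y(1-t)^2/t$ we obtain, for $|\upsilon|\le c_0$,
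\begin{equation}\label{geom}
|z|-\lambda_+\asymp|z-\lambda_+|\asymp\eta_0/|t| .
\end{equation}
Indeed, if $t_0\le1/2$, then $|tz|-\lambda_+|t|\ge\sqrt y\,\eta_0-Cc_0$. If $t_0>1/2$, then $z-\lambda_+$ has argument $O(c_0)$.

If moreover $|\upsilon+\ii c_0/2|\le c_0/4$, then $z\in\cD_c$ for a fixed $c$, with $\eta\asymp\eta_0$. We call such points $z$ \emph{outlier points}. We call $z=\lambda_++\sigma N^{-2/3}\zeta$, with $\zeta$ fixed and $\Im\zeta>0$, an \emph{edge point}.

\subsection{Gaussian entries}

In this subsection $X$ is Gaussian, while $\Psi$ and $\fn$ keep their original values. The $g_k^N$ are independent standard Gaussian vectors, independent of $Y$. We have
\begin{equation}\label{SG}
S-s=z\mathcal N-z(\mathsf m-m_2),\qquad \mathcal N(z)=\frac1N\sum_k\frac{g_k^Ng_k^{N*}-I_p}{z-\lambda_k}.
\end{equation}
Lemma \ref{lem:loop} gives
\[
\E\|\mathcal N\|^2\lesssim N^{-2}\,\E\sum_k|z-\lambda_k|^{-2}\lesssim N^{-1}\eta^{-1/2}.
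\]
By Lemma \ref{lem:rep}(i), $f=-m_1(V^*RV)(S-s)$. Together with (G1), this yields
\begin{equation}\label{L1}
\E\|f(z)\|\le C\Psi(z)\qquad\text{on }\cD_c .
\end{equation}

\emph{Edge points.} By \eqref{param}, $\sigma N^{1/3}(s/z-(1+\sqrt y)^{-1})\to-\sqrt\zeta$. So Lemma \ref{lem:loop} gives, for $T\ge1$,
\begin{equation}\label{norm}
\limsup_{N}\E|\ft_N(\ii T)+\sqrt{\ii T}|^2\le CT^{-2}.
\end{equation}
Also,
\[
\sum_{\fa_k^N\le-T}|\fa_k^N|^{-2}\le2T^{-1}|\Im\ft_N(\ii T)|,
\]
and the right side has expectation $O(T^{-1/2})$ for large $N$. By (G2) and Fatou's lemma, $\sum_k(1+\fa_k^2)^{-1}<\infty$ almost surely. The series defining $\cA-\ft I_p$ therefore converges at $\zeta=\ii$, by Kolmogorov's theorem. It converges locally uniformly off the poles, because its differences converge absolutely.

The same estimate shows that the tails of the series for $\ft_N(\zeta)-\ft_N(\ii T)$ are uniformly small in probability. So are those for $\cA_N-\ft_NI_p$, by a conditional variance bound. Both series thus converge in law, jointly, to their Airy counterparts.

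Take any subsequential limit of $(\ft_N(\ii T))_{T\in\mathbb N}$, jointly with the points. By \eqref{norm} and the Borel--Cantelli lemma, it differs from $-\sqrt{\ii T}$ by $o(1)$ almost surely. This proves that the limit in \eqref{airy} exists, and that $(\ft_N,\cA_N)\to(\ft,\cA)$ in finite-dimensional distributions. The limit is real on the real axis because $\ft_N$ is.

\emph{Outlier points.} Here $N\eta^{3/2}\to\infty$. By Lemma \ref{lem:loop}, the trace term in \eqref{SG} is $o_P(N^{-1/2}\eta^{-1/4})$. Given $Y$, the matrix $\sqrt N\eta^{1/4}\mathcal N$ is a sum of independent terms with coefficients at most $(N\eta^{3/2})^{-1/2}$. So Lyapunov's central limit theorem applies.

The conditional covariance of $\sqrt N\mathcal N_{ab}(z)$ and $\sqrt N\mathcal N_{ce}(z')$ is $(\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc})\,\mathsf m[z,z']$. By Lemma \ref{lem:loop}, and by Cauchy's estimate if $z$ is close to $z'$,
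\[
(\mathsf m-m_2)[z,z']=O_P\big((N\eta\eta')^{-1}\big)=o_P\big((\eta\eta')^{-1/4}\big).
\]
This also holds when $z'$ is the conjugate of an outlier point. By \eqref{param},
\[
\frac{zz'}{s(z)s(z')}\,m_2[z,z']=\frac1{1-tt'}=\sum_{n\ge0}(tt')^n .
\]
Hence, at outlier points, $\cZ_N/\fn$ has the same asymptotic law as $\cZ/\fn$ with all $\kappa_i$ set to zero in $\cZ$.

This remains true given $Y$ and $g_1^N,\dots,g_n^N$, for fixed $n$. For large $n$, these variables determine the values at edge points up to a small error. So the two families are asymptotically independent.

\subsection{General entries}

\emph{Proof of (ii).} Apply Lemma \ref{lem:comp} with $h=(1+\Psi^{-2}\|f\|_{\rm HS}^2)^{1/2}$, and sum over $\nu$. By \eqref{Qsum}, the bound \eqref{L1} holds for $\tilde X$. By Lemma \ref{lem:large}, $\|f-\tilde f\|\le\Psi$ throughout $\cD_c$ with probability $1-o(1)$.

Put $E=\lambda_++KN^{-2/3}$, and work on the event $\lambda_1(XX^*)\le E-N^{-2/3}$. Its probability is close to one for large $K$. For $N^{-2/3}\le|\varphi|\le\pi$, the point $Ee^{\ii\varphi}$ lies in $\cD_c$ for some $c=c(K)$, with $\eta\asymp|\varphi|$. Let $z_0=Ee^{\ii N^{-2/3}}$. For $|\varphi|\le N^{-2/3}$, the resolvent identity gives
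\[
\|f(Ee^{\ii\varphi})-f(z_0)\|\lesssim N^{-2/3}\|R(z_0)V\|^2+N^{-1/3}\lesssim\|f(z_0)\|+N^{-1/3}=O_P(N^{-1/3}).
\]

The function $z^2f(z)$ is analytic on $|z|\ge E$, including at infinity. By \eqref{geom}, for $|\upsilon|\le c_0$ the Poisson kernel of this domain is $O(\eta_0(\eta_0+|\varphi|)^{-2})$. Therefore
\[
\sup_{|\upsilon|\le c_0}\|z^2f(z)\|=O_P\Big(\int_{-\pi}^\pi\frac{\eta_0}{(\eta_0+|\varphi|)^2}\,\frac{|\varphi|^{-1/4}+\bar\beta^{1/2}}{\sqrt N}\,\mathrm d\varphi\Big)=O_P\Big(\frac{\fn(d)}{\sqrt N}\Big).
\]
By Lemma \ref{lem:rep}(i),
\begin{equation}\label{lin}
S-s=-m_1^{-2}f\,(I_p+f/m_1)^{-1}.
\end{equation}
Since $|zm_1|\asymp|s|\asymp1$, part (ii) follows.

\emph{Proof of (iii).} Form $\bff$ from $f$ at finitely many outlier and edge points, and from the trace at the edge points. Let $\mathcal L$ be a real linear functional with bounded coefficients, and put $\varphi_\nu=\E\exp(\ii\mathcal L\bff(X^{[\nu]}))$. Lemma \ref{lem:comp} gives
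\[
\varphi_\nu=(1-\gamma_\nu/2)\varphi_{\nu-1}+o(N^{-1}),\qquad \gamma_\nu=N^{-2}\sum_i(\beta_{i\nu}-3)(\mathcal L\mathcal Q_i)^2 .
\]
By \eqref{Qsum}, $\sum_\nu|\gamma_\nu|=O(1)$ and $\max_\nu|\gamma_\nu|=O(N^{-1}\log N)$. Together with Lemma \ref{lem:large}, this yields
\begin{equation}\label{char}
\E e^{\ii\mathcal L\bff(X)}=\exp\Big(-\frac1{2N}\sum_i\kappa_i(\mathcal L\mathcal Q_i)^2\Big)\,\E e^{\ii\mathcal L\bff(X^G)}+o(1).
\end{equation}
The edge points contribute $O(N^{-1/6}\log N)$ to the exponent.

By \eqref{lin}, at an outlier point $\cZ_N=-\sqrt Nf/(sm_1^2)+o_P(\fn)$. Under this linear map, $\mathcal Q_i/\sqrt N$ corresponds to the constant function $V^*e_ie_i^*V$. So the first factor in \eqref{char} adds exactly the term with $\kappa_i$ to the covariance of $W_0$.

At an edge point, \eqref{lin} shows that $\cA_N$ is a deterministic affine function of $\Psi^{-1}f$, up to $o_P(1)$. To treat $\ft_N$, take the logarithmic derivative of
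\[
\det(XX^*-z)=\det(X_2X_2^*-z)\det(S(z)-z).
\]
It gives
\[
\Tr R-Mm_1=N(\mathsf m-m_2)+O(1)+\Tr\big((V^*RV)^{-1}V^*R^2V\big).
\]
The last term is $O_P(\|RV\|^2)=O_P(N^{1/3})$. So $\ft_N$ is a deterministic affine function of the trace component of $\bff$, up to $o_P(1)$.

Combining \eqref{char} with the Gaussian case, we obtain the joint law asserted in (iii) for the values at outlier and edge points. By (ii), the $\mathcal Y_{N,d_a}$ are tight as analytic functions on $|\upsilon|<c_0$. So are the $\mathcal Y_{d_a}$, since $\E\|\cZ\|^2\lesssim\bar\beta+(1-|t|^2)^{-1}$. By the identity theorem, subsequential limits are determined by their values on the disc $|\upsilon+\ii c_0/2|\le c_0/4$. The joint law therefore extends to the values and derivatives at $\upsilon=0$. \qed

\end{document}
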